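# Uniqueness of generating families for Legendrian unknots in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jordan and Traynor proved that the maximal Legendrian unknot in $\mathbb R^3$ has a unique linear-quadratic at infinity generating family, up to stabilization and fiber-preserving diffeomorphism. We prove the same for the standard unknot in $\mathbb R^{2n+1}$, for every $n$. The obstruction to uniqueness lies in the kernel of the Hatcher–Waldhausen map, and the main step is to show that this map is injective on all homotopy groups. Uniqueness also holds over every closed stably parallelizable base, but fails over some other bases. As a further application, a Lagrangian homotopy sphere in $T^*S^n$ is diffeomorphic to $S^n$ for every even $n\ge 6$.

## 1 Introduction

A generating family encodes a Legendrian submanifold of a $1$-jet space $\mathcal J^1(M)$ by a family of functions parameterized by $M$. When the family is unique, everything extracted from it is an invariant of the Legendrian. Viterbo [Vi] and Théret [Th] proved uniqueness for quadratic at infinity families of the zero section. Jordan and Traynor [JT] proved it for linear-quadratic at infinity (LQ) families of the maximal unknot in $\mathbb R^3$, and used this to distinguish Legendrian links.

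The maximal unknot has an analogue in each dimension. In a coordinate chart $\mathbb R^n\subset M$, let $\Lambda_0$ be the Legendrian sphere with front
$$z=\pm\tfrac23\,(1-|x|^2)^{3/2}.$$
Any Legendrian isotopic to $\Lambda_0$ will be called a *standard unknot*.

The proof in [JT] uses a single gradient trajectory joining the two critical points in each fiber. In higher dimensions there is an obstruction to arranging this. Courte and Shende [CS] recently classified the larger class of *tame* generating families in terms of sheaves of spectra. For the unknot, their classification leaves a choice in $\pi_n(G/O)$. This group vanishes for $n=1$, but it contains the cokernel of the $J$-homomorphism. We show that LQ families realize only the trivial element.

**Theorem 1.1 (Uniqueness Theorem).** *For every $n\geq1$, a standard unknot in $\mathcal J^1(\mathbb R^n)=\mathbb R^{2n+1}$ has an LQ generating family, and any two are equivalent under stabilization and fiber-preserving diffeomorphism. The same holds in $\mathcal J^1(M)$ if $M$ is closed, connected and stably parallelizable.*

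Section 3 reduces this to a statement about the Hatcher–Waldhausen map $hw\colon G/O\to\mathcal H$, where $\mathcal H$ is the stable space of $h$-cobordisms of a point. Bökstedt [Bö] showed that $hw$ is a rational equivalence. Rognes [Ro] showed that it is injective on $2$-primary homotopy in low degrees. Section 4 treats all degrees and all primes.

**Theorem 1.2 (Injectivity Theorem).** *The map $hw_*\colon\pi_n(G/O)\to\pi_n(\mathcal H)$ is injective for every $n$.*

Section 5 proves two further results. The first shows that Theorem 1.1 needs some hypothesis on $M$.

**Theorem 1.3.** *If $M$ is closed, connected and nonorientable, and its dimension is divisible by $4$, then $\Lambda_0\subset\mathcal J^1(M)$ has infinitely many inequivalent LQ generating families.*

The second combines Theorem 1.2 with the results of [ACGK] and [AG].

**Corollary 1.4.** *Let $\Sigma_0,\Sigma_1$ be homotopy spheres of dimension $n\ge5$, and suppose that $\Sigma_0$ has a Lagrangian embedding in $T^*\Sigma_1$. Then, suitably oriented, they are equal in $\Theta_n/bP_{n+1}$. If $n$ is even, they are diffeomorphic.*

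Section 6 compares these results with earlier work.

## 2 Background information

### 2.1 Generating families

Let $M$ be $\mathbb R^n$ or a closed connected $n$-manifold. A function $F(x,q)$ on $M\times\mathbb R^N$ is a *generating family* for $\Lambda$ if $0$ is a regular value of $\partial_qF$ and $(x,q)\mapsto(x,\partial_xF,F)$ embeds $\{\partial_qF=0\}$ onto $\Lambda$. *Equivalence* is generated by fiber-preserving diffeomorphisms and by adding nondegenerate quadratic forms in new variables.

The family is *LQ* if, outside a compact subset of $M\times\mathbb R^N$, it is a nonzero multiple of $q_1$ plus a nondegenerate quadratic form in $q_2,\dots,q_N$. After a change of the variable $q_1$, it equals $q_1$ outside a compact set. We then call it *linear at infinity*.

A stabilization $q_1+\rho(x,q)+Q(t)$ of such a family can again be made linear at infinity; compare [ST, Lemma 3.8]. Choose a compactly supported $\beta(t)$, equal to $1$ on the unit ball, with $|\rho||\nabla\beta|\le\frac12|\nabla Q|$. Put $F_s=q_1+(1-s+s\beta)\rho+Q$. The bounded field $-\dot F_s\nabla_tF_s/|\nabla_tF_s|^2$ integrates to an equivalence between $F_0$ and the LQ family $F_1$.

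We use two known results.

**(F1)** Existence and uniqueness of LQ families persist under Legendrian isotopy [JT, Theorems 3.1 and 3.5].

**(F2)** Along their critical loci, two generating families of the same closed Legendrian differ, up to equivalence of germs, by adding a nondegenerate quadratic form that varies with the point [La, Theorem IV.1.10]; see also [CS, §2.2]. In particular, their germs along a disk in the Legendrian are equivalent.

### 2.2 Tubes

Let $G\subset QS^0$ be the monoid of stable self-equivalences of spheres, and $SG$ its identity component. A $j$-plane in $\mathbb R^{N-1}$ determines a *rigid tube*: the half-space $\{q_1\le0\}$ with a standard $j$-handle attached along the unit sphere of that plane. A *tube* is the image of a rigid tube under a compactly supported isotopy.

Let $\mathcal T$ be the stable space of tubes. Waldhausen [Wa, §3] constructed a map of fibration sequences
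$$\begin{array}{ccccc}G/O&\to&BO&\to&BG\\ \downarrow{\scriptstyle hw}&&\downarrow&&\|\\ \mathcal H&\to&\mathcal T&\to&BG.\end{array}\tag{2.1}$$
Here $BO\to\mathcal T$ is given by rigid tubes, and $\mathcal T\to BG$ records the underlying spherical fibration. Let $\iota\colon BG=BGL_1(\mathbb S)\to A(*)$ be the standard map to the algebraic $K$-theory of the sphere spectrum.

**(W1)** The composite $\mathcal T\to BG\to A(*)$ factors through the unit $QS^0\to A(*)$ [Wa, §3].

**(W2)** $\mathcal H$ is a connected infinite loop space [WJR].

**(W3)** $hw$ is a rational equivalence [Bö].

### 2.3 The cokernel of $J$

Localize at a prime $p$. Let $\mathrm{Cok}$ be the homotopy fiber of Sullivan's map $e\colon G/O\to BSO$. It is connected and has finite homotopy groups. The following facts can be found in [MM, Chapter 5].

**(C1)** (Sullivan) The map $\mathrm{Cok}\to G/O$ has a left homotopy inverse. For $n\geq2$, the composite $SG\to G/O\to BSO$ induces the unit map $d_{\mathbb R}\colon\pi_n^s\to\pi_nKO$.

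**(C2)** (Hodgkin–Snaith [HS]) $\mathrm{Cok}$ is acyclic for $K$-theory. Hence all maps from $\mathrm{Cok}$ or $\mathrm{Cok}\times\mathrm{Cok}$ to $SO$, $BSO$ or $BU$ are null-homotopic.

## 3 Existence and uniqueness of LQ generating families

In this section $F$ is a linear at infinity family for $\Lambda_0$, and $F_x=F(x,\cdot)$. Fix $a>1$ so large that $F=q_1$ wherever $|F|\ge a$ or $|q_1|\ge a$. A *gradient field* for $F$ is its fiberwise gradient for a metric that is Euclidean outside a compact set.

For $N=1+k+l$, our model is
$$g(x,w,u,v)=(1-|x|^2)w-\tfrac13w^3-|u|^2+|v|^2,\qquad(w,u,v)\in\mathbb R\times\mathbb R^k\times\mathbb R^l,$$
with its Euclidean fiberwise gradient $X_g$. It generates $\Lambda_0$. The bounded trajectories of $X_g$ fill the ball
$$\mathbb D=\{u=v=0,\ |x|^2+w^2\le1\}.$$
The critical locus $\partial\mathbb D$ has hemispheres $S_\pm=\partial\mathbb D\cap\{\pm w\ge0\}$. For $|x|<1$, the lower critical point has index $k$ and the upper one has index $k+1$.

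A *chart along* $A\subset\mathbb D$ is a fiber-preserving open embedding $\phi$ of a neighborhood of $A$ such that $F\circ\phi=g$.

### 3.1 Uniqueness of elementary families

Call $F$ *elementary of type $(k,l)$* if it has a chart $\phi$ along $\mathbb D$ and a gradient field $X$ such that:

- $X$ is a positive multiple of $\phi_*X_g$ near $\phi(\mathbb D)$;
- every bounded trajectory of $X$ lies in $\phi(\mathbb D)$.

The next proof follows the last part of the proof of [JT, Theorem 3.6].

**Proposition 3.1.** *Two elementary families $F,F'$ of the same type differ by a fiber-preserving diffeomorphism.*

*Proof.* Take a small neighborhood $U$ of $\mathbb D$. There is a smaller neighborhood $U'$ such that every trajectory segment with both ends in $\phi(U')$ stays in $\phi(U)$. Otherwise a limit of segments would give a bounded trajectory through a point of $\phi(\partial U)$. The same holds for $X_g$.

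At each end, a trajectory either converges to a critical point or has values tending to $\pm\infty$. Matching trajectories and values therefore extends $\phi|_{U'}$ to an open embedding of the union of all trajectories meeting $U'$, still with $F\phi=g$. Extend the chart $\phi'$ of $F'$ in the same way.

The model trajectories that converge upward to a critical point meet the level $-a$ in
$$\Delta=\{g=-a,\ v=0,\ |x|\le1,\ w\ge-\sqrt{1-|x|^2}\}.$$
This is a family of $k$-disks. It has arbitrarily small neighborhoods in $\{g=-a\}$ that are $(N-1)$-disk bundles over a ball in $M$.

The level $-a$ of both $F$ and $F'$ is $M\times\mathbb R^{N-1}$. Two fiberwise embeddings of such a disk bundle in it are isotopic, up to a reflection, because the base is a ball. Isotopy extension gives a fiber-preserving diffeomorphism $\Theta$ of $M\times\mathbb R^{N-1}$ with $\Theta\phi=\phi'$ near $\Delta$.

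On trajectories that cross the level $-a$ outside $\phi(\Delta)$, define $\Phi$ by applying $\Theta$ and matching values. On trajectories that pass sufficiently near $\phi(\mathbb D)$, put $\Phi=\phi'\phi^{-1}$. These two open sets cover $M\times\mathbb R^N$, and the definitions agree on the overlap. The inverse is constructed in the same way, and $F'\Phi=F$. ∎

### 3.2 The obstruction to being elementary

By (F2), after stabilization any $F$ has a chart $\phi$ along the disk $S_-$. Stabilize further so that
$$k\ge n+3,\qquad l\ge k+n+3.\tag{3.1}$$
These inequalities justify the uses of general position and stability below.

Choose a gradient field $X$ equal to $\phi_*X_g$ near $\phi(S_-)$. Let $D=\{|x|\le r\}$, with $r<1$ close to $1$. Over $|x|\geq r$, all bounded trajectories then lie in the chart. Indeed, the two critical values are close together, while leaving the chart changes $F$ by a definite amount. Following trajectories upward, extend $\phi$ to a chart along $\mathbb D\cap(\{w\le0\}\cup\{|x|\ge r\})$.

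For $x\in D$ we use the following notation.

- $V_x=F_x^{-1}(0)$.
- $B_x\subset V_x$ is the ascending $l$-sphere of the lower critical point. The coordinates $u$ frame its normal bundle.
- $\kappa_x\colon V_x\to S^k=\mathbb R^k\cup\infty$ is the resulting Pontryagin–Thom collapse.
- $\gamma_x$ is the negative eigenspace at the upper critical point, and $\alpha_x\colon S(\gamma_x)\to V_x$ is the descending $k$-sphere.

The map $\kappa_x$ extends to a homotopy equivalence $\{F_x\le0\}\to S^k$. Up to homotopy, $\{F_x\le0\}$ is $V_x$ with an $(l+1)$-cell attached. So $\kappa_x$ is $l$-connected. Since $\mathbb R^N$ is contractible, $t_x=\kappa_x\alpha_x$ is a homotopy equivalence.

Over $\partial D$ the chart trivializes $\gamma$, and $0$ has a single regular preimage under $t_x$. Maps of spheres with a single regular preimage of $0$, at a given point and with a given derivative, form a contractible space. So $t|_{\partial D}$ is canonically homotopic to a constant family of linear isomorphisms. The pair $(\gamma,t)$ therefore defines a class
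$$\xi\in\pi_n(G/O).$$
We will not need to know that $\xi$ is independent of the choices.

**Proposition 3.2.** *If $\xi=0$, then $F$ is elementary.*

*Proof.* This is Milnor's preparation for cancellation [Mi, §5], with parameters. All constructions are relative to a neighborhood of $\partial D$.

Since $\xi=0$, the framing of $\gamma|_{\partial D}$ extends over $D$ in such a way that $t$ becomes homotopic to the constant family. Over $\partial D$, the full frame $d\phi$ at the upper critical point is homotopic along $\mathbb D$ to the frame at the lower one, and the latter extends over $D$. Since $l>n$, the framing of the positive eigenspaces at the upper critical points extends too.

The Morse lemma with parameters now gives a chart $\phi_+$ along $S_+\cap\{x\in D\}$ that induces these framings and agrees with $\phi$ near $\partial D$. Deform $X$ so that it equals $(\phi_+)_*X_g$ near the upper critical points. Following trajectories downward, $\phi_+$ embeds in $V_x$ a neighborhood of the model descending sphere
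$$Y_x=\{g_x=0,\ v=0,\ w\ge0\}\subset\{g_x=0\}.$$
Call this embedding $\tilde\alpha_x$. We identify its restriction to $Y_x$ with $\alpha_x$.

The flow identifies $V_x\setminus B_x$ with the complement of a $(k-1)$-sphere in $\mathbb R^{k+l}$, which is $(l-1)$-connected. So there is a family $\beta_x\colon Y_x\to V_x$ that equals $\alpha_x$ near $\partial D$, equals $\phi$ near the origin, and misses $B_x$ elsewhere. By general position we may take each $\beta_x$ to be an embedding.

Under $\kappa_x\beta_x$ the point $0$ has a single preimage, with the standard derivative. Thus $\kappa\beta\simeq\kappa\alpha$. Since $\kappa$ is $l$-connected, $\alpha$ and $\beta$ are homotopic. By general position they are fiberwise isotopic. We realize this isotopy by changing $X$ just above the level $0$ [Mi, Lemma 4.7], and so may assume that $\alpha=\beta$.

Near the origin, $\tilde\alpha$ and $\phi$ are now tubular neighborhoods of the same family of $k$-disks. Up to isotopy they differ by a map $(D,\partial D)\to(O(l),1)$. Remove this difference by rotating the $v$-coordinates of $\phi_+$, which preserves $g$ and $X_g$. A further isotopy, fixing the descending spheres, makes $\tilde\alpha=\phi$ near the origin.

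The charts $\phi$ and $\phi_+$ then glue along trajectories to a chart along $\mathbb D$. Each descending sphere meets $B_x$ only at $\phi(x,0)$, so there are no other bounded trajectories. ∎

### 3.3 The obstruction and the Hatcher–Waldhausen map

Suppose that $M$ is closed, and let $c\colon M\to D/\partial D=S^n$ be the collapse.

**Proposition 3.3.** *The composite $hw\circ\xi\circ c\colon M\to\mathcal H$ is null-homotopic.*

*Proof. Step 1: we continue the two critical points over all of $M$.* Write $g_s=sw-\frac13w^3-|u|^2+|v|^2$ and $\sigma=1-r^2$. Increasing $r$ does not change $\xi$, so $\sigma$ may be taken as small as we like. For a small fixed $\delta$, consider the box
$$\mathcal B=\{|u|^2+|v|^2\le\delta^2,\ |g_{-\sigma}|\le\delta\}.$$
For all small $\sigma$, the box lies in the chart over the shell $|1-|x|^2|\le\sigma$. Its interior contains the support of a fixed bump function $\chi$ that equals $1$ near the origin.

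Put $h_x=F_x$ for $x\in D$. Over the shell, with $s=1-|x|^2$, put
$$h_x=F_x+(\sigma-s)\chi w.$$
This equals $g_\sigma$ where $\chi=1$, and for small $\sigma$ it has no other critical points.

Over the remaining part $M'$ of $M$, the function $F_x$ has no critical points. Flowing up from the level $-a$ identifies it with $q_1$. We claim that the embeddings $\phi_x\colon\mathcal B\to\mathbb R^N$ with $F_x\phi_x=g_{-\sigma}$ extend from $\partial M'$ to $M'$.

The coordinates $(g_{-\sigma},u,v)$ identify $\mathcal B$ with $[-\delta,\delta]\times D^{N-1}$. So the space of such embeddings is homotopy equivalent to $O(N-1)$, by taking the derivative at the origin. In $GL(N)$, the boundary family $S^{n-1}\to O(N-1)$ is homotopic to $d\phi$, up to a constant matrix. This is null-homotopic because $\phi$ is defined along the disk $S_-$. The claim follows by stability.

Over $M'$, put $h_x=F_x+2\sigma\chi w$ in these boxes. Every $h_x$ now has exactly two critical points, with values of opposite signs. The lower negative eigenspaces are framed by $u$. Outside $D$ there is just one connecting trajectory, the one in the box. So the pair $(\gamma,t)$, formed from $h$ over all of $M$, is classified by $\xi\circ c$.

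*Step 2: we construct a family of tubes.* We use the following consequence of general position and the uniqueness of tubular neighborhoods.

(∗) Start with a family of domains isotopic to the constant half-space. Attach embedded handles with cores $D(\zeta_x)$, where $\zeta$ is a vector bundle of rank at most $k+1$. The result is isotopic to the family of rigid tubes of $\zeta$, compatibly with the collapse maps to the spheres $S^{\zeta_x}$.

By (∗), the family $T_x=\{h_x\le0\}$ is isotopic to a constant rigid tube. Transport a cancelling disk for that tube back along the isotopy. This gives a trivial family of $(k+1)$-disks $E^0_x$ attached to $T_x$. On their boundaries, $\kappa$ is fiberwise homotopic to the identity.

Let $E_x=D(\gamma_x)$ be the descending disk of the upper critical point. By general position we may assume $E_x\cap E^0_x=\emptyset$. Thicken both disks to handles.

The family $T\cup E^0$ is isotopic to the constant half-space by construction. So is $T\cup E$, since the gradient flow deforms it to $\{h_x\le a\}=\{q_1\leq a\}$. Hence (∗) applies in two ways to
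$$Z=T\cup E\cup E^0.$$
It shows that $Z$ is isotopic both to the rigid tubes of $\gamma$ and to a constant family. This is a null-homotopy of $M\xrightarrow{\gamma}BO\to\mathcal T$.

The induced trivialization of the spherical fibration is
$$S^\gamma=Z/(T\cup E^0)\xleftarrow{\ \simeq\ }Z\xrightarrow{\ \simeq\ }Z/(T\cup E)=S^{k+1}.$$
Both attaching maps are homotopy equivalences onto $T$, so this is the suspension of $t$, up to a fixed reflection. A fixed reflection does not change a class in $[M,G/O]$. Thus $\xi\circ c$ lifts to the homotopy fiber of $BO\to\mathcal T$. By (2.1), this is the homotopy fiber of $hw$. ∎

### 3.4 Proof of Theorem 1.1, assuming Theorem 1.2

By (F1) it suffices to treat $\Lambda_0$. For existence, take a function on $M\times\mathbb R$ that equals $(1-|x|^2)w-\frac13w^3$ near $\mathbb D$, has negative $w$-derivative off $\mathbb D$, and equals $-w$ outside a compact set.

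For uniqueness, suppose first that $M$ is closed and stably parallelizable. The Pontryagin–Thom construction gives $c$ a stable right inverse. By (W2), the map $c^*\colon\pi_n\mathcal H\to[M,\mathcal H]$ is injective, so Proposition 3.3 gives $hw_*\xi=0$. If $M=\mathbb R^n$, then $F$ extends by $q_1$ over $S^n$, and the same conclusion follows.

Theorem 1.2 gives $\xi=0$. By Proposition 3.2, any two LQ families become elementary after stabilization to a common type satisfying (3.1). By Proposition 3.1, they are equivalent. ∎

## 4 Injectivity of the Hatcher–Waldhausen map

We define operations $\lambda_m$ on stable cohomotopy. We show that for large $m$ they vanish on the classes that lift to $\mathcal T$, and that they are bijective on the homotopy of $\mathrm{Cok}$.

Fix a prime $p$. For a connected complex $X$ with finite skeleta, let $\tilde\pi^0(X)$ denote the $p$-primary part of its reduced stable cohomotopy. This is a profinite ring without unit. The map $y\mapsto1+y$ identifies it with $[X,SG_{(p)}]$.

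Let $\mathbb T$ be the circle group and $C_m\subset\mathbb T$ the subgroup of order $m$. For $m>1$ a power of $p$, the Segal conjecture [Ca] and the tom Dieck splitting show that the norm and inflation maps give a $p$-adic equivalence
$$\Sigma^\infty_+BC_m\ \vee\ \mathbb S^{h(C_m/C_p)}\longrightarrow\mathbb S^{hC_m}=F(BC_{m+},\mathbb S).\tag{4.1}$$
Both maps commute with the residual action of $\mathbb T/C_m$.

For $y\in\tilde\pi^0(X)$, the $m$-th smash power of $1+y$ is a class $P_m(1+y)\in\pi^0(X\times BC_m)$. Regard it as a map from $X$ to $\mathbb S^{hC_m}$, and let $\theta_m(y)$ be its first component in (4.1). Define
$$\lambda_m(y)\in\tilde\pi^0(X)$$
to be the image of $\theta_m(y)$ under $BC_m\to *$. This operation is induced by a pointed self-map of the zero component of $QS^0$, localized at $p$.

### 4.1 A trace calculation

**Proposition 4.1.** *Let $n\ge2$, and suppose that $y\in\pi_n^s=\pi_{n+1}BG$ lifts to $\pi_{n+1}\mathcal T$.*

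(a) *$d_{\mathbb R}(y)=0$.*

(b) *If $y$ is $p$-primary, then $\lambda_m(y)=0$ for all large powers $m$ of $p$.*

*Proof.* By (W1), $\iota_*y$ is the image under the unit of some $z\in\pi_{n+1}^s$. Apply the trace $A(*)\to THH(\mathbb S)^{h\mathbb T}=\mathbb S^{h\mathbb T}$. The image $\tau(y)$ of $\iota_*y$ is then the constant class $z$.

Let $d$ be the degree one operator by which the invariantly framed circle, as an element of $\pi_1^s((\mathbb T/C_m)_+)$, acts on a spectrum with $\mathbb T/C_m$-action. We claim that for all $m\geq 1$,
$$\tau(y)|_{BC_m}=\pm\,d\bigl(P_m(1+y)-1\bigr)\quad\text{in }\pi_{n+1}\mathbb S^{hC_m}.\tag{4.2}$$

On $BSG$, the trace is adjoint to the $\mathbb T$-map
$$BSG\to LBSG\simeq B^{\mathrm{cy}}SG\to SG,$$
which is the inclusion of constant loops followed by multiplication [BHM, Sc]. Write $SG=\Omega^\infty\mathfrak g$ for the multiplicative infinite loop structure. The map above is $\Omega^\infty$ of
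$$\Sigma\mathfrak g\to F(\mathbb T_+,\Sigma\mathfrak g)\simeq\mathbb T_+\wedge\mathfrak g\to\mathfrak g,$$
where the middle equivalence is Atiyah duality for $\mathbb T$. So, in $\mathfrak g$-cohomology, $\tau(y)$ is up to sign the integral of $1+y$ along the fibers of $E\mathbb T\to B\mathbb T$.

Factor this bundle as $E\mathbb T\to BC_m\xrightarrow{\pi}B\mathbb T$. Integration along the first map is the multiplicative transfer, which gives $P_m(1+y)$. Since $\pi$ is a principal $\mathbb T/C_m$-bundle, base change gives $\pi^*\pi_!=d$. Thus $\tau(y)|_{BC_m}=\pm dP_m(1+y)$ in $\mathfrak g$-cohomology.

Now $P_m(1+y)$ is a pointed map $S^n\wedge BC_{m+}\to SG$. The framed circle is represented by a map of spaces $S^3\to S^2\wedge S^1_+$. Since $n\ge2$, the operator $d$ is therefore precomposition with a map of spaces. It does not depend on the infinite loop structure of the target, so it may be computed in stable cohomotopy. This proves (4.2).

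(a) For $m=1$, equation (4.2) says $z=\eta y$, which is a theorem of Bökstedt and Waldhausen [BW]. The map $BG\to A(*)\to K(\mathbb Z)$ factors through $BGL_1(\mathbb Z)$. Hence $\eta y$ maps to zero in $K_{n+1}(\mathbb Z)$.

Suppose that $d_{\mathbb R}(y)\ne0$. Then $n\equiv1$ or $2\pmod 8$.

- If $n\equiv1$, then $d_{\mathbb R}(\eta y)\ne0$. But $d_{\mathbb R}$ factors through $K_{n+1}(\mathbb Z)$.
- If $n\equiv2$, then the real $e$-invariant of $\eta y$ is $\frac12$ [Ad, §§3, 12]. This invariant also factors through $K_{n+1}(\mathbb Z)$ [Qu].

Both cases are contradictory.

(b) A constant class lies in the second summand of (4.1), and $d$ preserves the splitting. So (4.2) gives $d\,\theta_m(y)=0$. On the first summand, base change gives $d=\pi^!\pi_*$, where
$$\pi^!\colon\pi_n^s(B\mathbb T_+)\otimes\mathbb Z_p\to\pi_{n+1}^s(BC_{m+})\otimes\mathbb Z_p$$
is the circle transfer.

These transfers identify their source with the inverse limit of their targets [BHM, §5]. The torsion subgroup of the source is finite, so $\pi^!$ is injective on it for large $m$. The class $\pi_*\theta_m(y)$ is torsion because $\pi_n^s(BC_{m+})$ is finite. It therefore vanishes for large $m$. Its image under $B\mathbb T\to*$ is $\lambda_m(y)$. ∎

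### 4.2 Burnside ring calculations

Let $P$ be a finite $p$-group, and let $I(P)$ be the augmentation ideal of its Burnside ring. The Segal conjecture gives $\tilde\pi^0(BP)=I(P)\otimes\mathbb Z_p$. An element $y$ is determined by its *marks* $y_H\in p\mathbb Z_p$, which count the fixed points of the subgroups $H\le P$.

**Lemma 4.2.** *For $y\in\tilde\pi^0(BP)$, the limit $\lambda(y)=\lim_m\lambda_m(y)$ exists. With $u=1+y$, its marks are*
$$\lambda(y)_H=\Bigl(1-\frac1p\Bigr)\log u_H+\sum_{\chi\ne1}\frac{\log u_{\ker\chi}-\log u_{\ker\chi^p}}{|\chi|}.\tag{4.3}$$
*The sum is over the nontrivial homomorphisms $\chi\colon H\to\mathbb T$, and $|\chi|$ is the order of $\chi$. If $H$ is not cyclic, the total coefficient of $\log u_H$ is a $p$-adic unit.*

*Proof.* First let $y\in I(P)$, and represent $u$ by an equivariant self-map $f$ of a representation sphere. Then $P_m(u)$ comes from the element $f^{\wedge m}$ of the Burnside ring of $P\times C_m$. Its mark at the graph of $\chi\colon H\to C_m$ is $u_{\ker\chi}^{m/|\chi|}$.

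The splitting (4.1) separates the orbits on which $C_m$ acts freely from those fixed by $C_p$. The latter make up $f^{\wedge m/p}$. Its mark at the graph of $\chi$ is $u_H^{m/p}$ if $\chi=1$, and $u_{\ker\chi^p}^{m/|\chi|}$ otherwise.

The class $\lambda_m(y)$ is the quotient of the free part by $C_m$. For a $P\times C_m$-set $Z$ on which $C_m$ acts freely,
$$|(Z/C_m)^H|=\frac1m\sum_{\chi\colon H\to C_m}|Z^{\operatorname{graph}\chi}|.$$
So for $m\ge|P|$,
$$\lambda_m(y)_H=\frac1m\Bigl[u_H^m-u_H^{m/p}+\sum_{\chi\ne1}\bigl(u_{\ker\chi}^{m/|\chi|}-u_{\ker\chi^p}^{m/|\chi|}\bigr)\Bigr].$$
By continuity this holds for all $y\in I(P)\otimes\mathbb Z_p$. For $b\in1+p\mathbb Z_p$ we have $(b^m-1)/m\to\log b$, and (4.3) follows.

Let $\Phi(H)$ be the Frattini subgroup, and let $|H/\Phi(H)|=p^\rho$. A term $\log u_H$ occurs in the sum exactly when $|\chi|=p$. The total coefficient is therefore
$$1-\frac1p-\frac{p^\rho-1}{p}=1-p^{\rho-1}.$$
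If $H$ is not cyclic, then $\rho\ge2$ and this is a unit. ∎

### 4.3 The operations on the cokernel of $J$

All spaces $SG$, $G/O$, $BSO$ in this subsection are localized at $p$. By (C2), the map $\mathrm{Cok}\to G/O$ lifts to $i\colon\mathrm{Cok}\to SG$. By (C1), $i$ has a left inverse $R\colon SG\to G/O\to\mathrm{Cok}$. Define
$$\mathcal N(X)=\{y\in\tilde\pi^0(X)\mid 1+y\text{ factors through }i\}.$$
This is the fixed set of the natural idempotent operation $\varepsilon(y)=iR(1+y)-1$. In particular it is closed.

**Lemma 4.3.**

(a) *$\mathcal N(X)$ is closed under sums, negatives, products and each $\lambda_m$.*

(b) *If $y\in\mathcal N(BP)$, then $y_H=0$ for every cyclic $H\le P$.*

(c) *Let $p=2$ and $y\in\mathcal N(BP)$. If $y_K=0$ for all proper subgroups $K$ of $H$, then $y_H\in4\mathbb Z_2$.*

*Proof.* (a) It suffices to show that every map $f$ from $\mathrm{Cok}$ or $\mathrm{Cok}\times\mathrm{Cok}$ to $SG$ factors through $i$. By (C2), the image of $f$ in $G/O$ is killed by $e$, so it comes from a map $f'$ to $\mathrm{Cok}$. Then $f$ and $if'$ differ by a map to $SO$, which is null by (C2).

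(b) By (C2), $y$ maps to zero in $\tilde K^0(BP)$. By Atiyah's completion theorem [At], its permutation character vanishes. The value of this character at an element is the mark at the cyclic group it generates.

(c) We may assume $H=P\neq 1$. The marks $y_P$ of all such $y$ form a closed subgroup of $\mathbb Z_2$. If this subgroup is not contained in $4\mathbb Z_2$, we may choose $y$ with $y_P=-2$. Then $1+y$ has mark $-1$ at $P$ and mark $1$ at every proper subgroup.

Let $W=\mathbb R[P/\Phi(P)]$. The dimension of $W^K$ is $[P:K\Phi(P)]$, which is even unless $K=P$. So $1+y$ is the class of the linear map $-1$ on $S^W$. It therefore factors through $SO$, and its image in $G/O$ is trivial. Hence $y=\varepsilon(y)=0$, a contradiction. ∎

**Lemma 4.4.** *For every finite group $\Gamma$, the limit $\lambda=\lim\lambda_m$ exists on $\mathcal N(B\Gamma)$ and maps it onto itself.*

*Proof.* Restriction to a Sylow $p$-subgroup $P$ embeds $\mathcal N=\mathcal N(B\Gamma)$ as a closed subring of $\tilde\pi^0(BP)$. By Lemmas 4.2 and 4.3(a), the limit exists and preserves $\mathcal N$. By (4.3),
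$$\lambda(y+y'+yy')=\lambda(y)+\lambda(y').\tag{4.4}$$

List the subgroups $H_1,\dots,H_s$ of $P$ in order of nondecreasing size. Let $\mathcal N_j\subset\mathcal N$ consist of the elements whose marks at $H_1,\dots,H_{j-1}$ vanish. By (4.3), $\lambda$ preserves $\mathcal N_j$.

The marks at $H_j$ of the elements of $\mathcal N_j$ form an ideal $\mathfrak a_j\subset p\mathbb Z_p$. By Lemma 4.3, this ideal is zero if $H_j$ is cyclic, and it lies in $4\mathbb Z_2$ if $p=2$. If $H_j$ is not cyclic, Lemma 4.2 shows that $\lambda$ acts on these marks by
$$b\mapsto(\text{unit})\cdot\log(1+b).$$
In every case, $\lambda$ maps $\mathfrak a_j$ onto itself.

We prove $\lambda(\mathcal N_j)=\mathcal N_j$ by descending induction, starting from $\mathcal N_{s+1}=0$. Given $z\in\mathcal N_j$, choose $y\in\mathcal N_j$ with $z-\lambda(y)\in\mathcal N_{j+1}$. By induction, $z-\lambda(y)=\lambda(y')$ for some $y'\in\mathcal N_{j+1}$. Now apply (4.4). ∎

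**Proposition 4.5.** *For each $n\ge1$ and all large $m$, the operation $\lambda_m$ is a bijection of $\mathcal N(S^n)$.*

*Proof.* Let $z\in\mathcal N(S^n)$. By the Barratt–Priddy–Quillen theorem [BP], $z\colon S^n\to QS^0$ factors through a map $f\colon S^n\to B\Gamma^+$, where $\Gamma$ is a large symmetric group and $B\Gamma^+$ is the plus construction. Thus $z=f^*y$ for some
$$y\in\tilde\pi^0(B\Gamma^+)=\tilde\pi^0(B\Gamma).$$
Replacing $y$ by $\varepsilon(y)$, we may assume $y\in\mathcal N(B\Gamma)$.

By Lemma 4.4, $y=\lim\lambda_m(y')$ for some $y'\in\mathcal N(B\Gamma)$. The map $f^*$ is continuous and has finite target. So $z=\lambda_m(f^*y')$ for all large $m$, and $f^*y'\in\mathcal N(S^n)$.

Since $\mathcal N(S^n)$ is finite, $\lambda_m$ is onto for all large $m$. It is then bijective. ∎

### 4.4 Proof of Theorem 1.2

The space $G/O$ is simply connected, so assume $n\ge2$. Let $hw_*\xi=0$. By (W3), $\xi$ has finite order, and we may assume that it is $p$-primary.

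The map $\pi_nBO\to\pi_nBG$ is injective on torsion [Ad, Theorems 1.1 and 1.3]. So $\xi$ maps to zero in $\pi_nBO$, and hence comes from a $p$-primary class $y\in\pi_{n+1}BG=\pi_n^s$. By (2.1), every such $y$ lifts to $\pi_{n+1}\mathcal T$.

Proposition 4.1(a) and (C1) give $e_*\xi=0$. Thus $\xi$ comes from $\pi_n\mathrm{Cok}$, and we may choose $y$ in $\mathcal N(S^n)$. Proposition 4.1(b) gives $\lambda_m(y)=0=\lambda_m(0)$ for large $m$. By Proposition 4.5, $y=0$. Hence $\xi=0$. ∎

## 5 Other bases and Lagrangian spheres

*Proof of Theorem 1.3.* We use Hatcher's construction. Since $4$ divides $n$, there is a class $(\gamma,t)\in\pi_n(G/O)$ whose bundle $\gamma$ has infinite order in $\pi_nBO$. Start with the explicit family $F$ of §3.4, stabilized so that (3.1) holds.

Over a small disk $D'\subset D$, the set $\{F_x\le a\}$ is obtained from $\{F_x\le0\}$ by attaching a trivial family of $(k+1)$-handles. Relative to $\partial D'$, replace these by handles $D(\gamma)\times D(\gamma^\perp)$, where $\gamma\oplus\gamma^\perp$ is trivial. Attach them along embeddings $\alpha$ with $\kappa\alpha\simeq t$.

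Such embeddings exist by the connectivity of $\kappa$ and general position. Their normal bundles are isomorphic to $\gamma^\perp$, relative to $\partial D'$, because $V_x$ is stably parallelized and $l$ is large. Give the new handles their usual Morse functions, with the old critical values.

The result generates $\Lambda_0$. Between the levels $\pm a$, its domain is a bundle of compactly supported $h$-cobordisms on $\mathbb R^{N-1}$. The classifying map is constant outside $D'$. On $D'$ it represents some class $b$ in $\pi_n$ of the space of such $h$-cobordisms.

Make this modification in $2j$ disjoint disks. Sliding half of them around an orientation-reversing loop of $M$ changes their classes from $b$ to $-b$. So the classifying map is null-homotopic, and the bundle is trivial relative to its bottom and sides. Choose a trivialization that carries the function to $q_1$ on a collar of the top, and extend by $q_1$. This gives a linear at infinity family $F^{(j)}$ for $\Lambda_0$.

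For any family, the negative eigenspaces over the two hemispheres glue along the cusp edge to a stable vector bundle on $\Lambda_0$. Its reduced class is unchanged by equivalence. For $F^{(j)}$ this class is $2j\gamma$, so these families are pairwise inequivalent. ∎

**Remark 5.1.** Over $M=\mathbb R^n$, some authors only require the support of $F-q_1$ to be proper over $M$. With that weaker condition, the construction above also gives infinitely many families when $4$ divides $n$, since every bundle over $\mathbb R^n$ is trivial. So compactness in the definition of an LQ family is needed for Theorem 1.1.

*Proof of Corollary 1.4.* By [ACGK], the Lagrangian has a generating function on a bundle of tubes over $\Sigma_1$. Let $y\in\pi_nBG=\pi^s_{n-1}$ be the image of the class of this bundle in $\pi_n\mathcal T$. Álvarez-Gavela shows, using [BW], that
$$[\Sigma_0]-[\Sigma_1]\in\Theta_n/bP_{n+1}\subset\operatorname{coker}J$$
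is represented by $\eta y$ [AG, §1.3 and the proof of Theorem 1.5].

By (2.1), the image of $y$ in $\pi_{n-1}(G/O)$ is killed by $hw_*$. By Theorem 1.2 it is zero, so $y=J(\beta)$ for some $\beta\in\pi_{n-1}O$. Then $\eta y=J(\beta\circ\eta)$, which vanishes in $\operatorname{coker}J$. For even $n$ we have $bP_{n+1}=0$, which gives the last statement. ∎

## 6 Comparison to other results

**Generating families.** For $n=1$ the group $\pi_1(G/O)$ vanishes, and §§3.1–3.2 alone recover the theorem of [JT]. Those subsections give a direct proof, for the unknot, of the part of the Courte–Shende classification that we need; higher-dimensional unknots are discussed in [CS, §7.1]. The new point is that the obstruction vanishes for every LQ family. We have not determined exactly which closed manifolds $M$ have the uniqueness property.

**The Hatcher–Waldhausen map.** The connection between generating families and pseudoisotopy goes back to Eliashberg and Gromov [EG]. Kragh [Kr] identified their space $\mathcal M_\infty$ of functions with a single critical point as the homotopy fiber of $hw$. Proposition 3.3 is in the same spirit. Theorem 1.2 gives
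$$\pi_n\mathcal M_\infty\cong\operatorname{coker}\bigl(hw_*\colon\pi_{n+1}(G/O)\to\pi_{n+1}\mathcal H\bigr).$$
For example, [Kr, Table 1] leaves open whether $\pi_9\mathcal M_\infty$ is $\mathbb Z/3$ or $0$. Both $\pi_{10}(G/O)$ and $\pi_{10}\mathcal H$ have order $6$, so it is $0$.

Equation (4.2) is a version of the familiar $d\log$ formula for the trace of a unit. Formula (4.3) resembles Rezk's logarithm [Re] and the Oliver–Taylor logarithm for group rings.

**Lagrangian spheres.** For Lagrangians in $T^*S^n$ with $n$ odd, Corollary 1.4 follows from work of Abouzaid and of Ekholm, Kragh and Smith [Ab, EKS]. In general the difference $[\Sigma_0]-[\Sigma_1]$ was known to be a multiple of $\eta$, and hence $2$-torsion [AG, AACK]. Porcelli and Smith obtained this by another method; see the discussion in [AG].
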